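\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Lemma}[thm]{Lemma}
\newtheorem{Corollary}[thm]{Corollary}
\newtheorem{Proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{definition}[thm]{Definition}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{remark}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Db}{\mathrm{D}^b}
\newcommand{\QS}{\mathrm{QS}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
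\newcommand{\ft}{\mathfrak{t}}

\title{Derived Categories and Quantum Spectra of\\ Fano Quiver Moduli Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a Fano quiver moduli space. We construct a semiorthogonal decomposition of $\Db(X)$ with one component for each point of the small quantum spectrum. Each component has a full exceptional collection, components with the same eigenvalue of $c_1$ are completely orthogonal, and twisting by $\cO_X(1)$ rotates the spectrum. This proves the conjecture of Kuznetsov and Smirnov for all such $X$, except for invariance under the non-identity components of $\mathrm{Aut}(X)$.
\end{abstract}

\section{Introduction}

Mirror symmetry suggests that the quantum cohomology of a complex Fano variety $X$ dictates how its derived category breaks into pieces. Dubrovin \cite{Dub} predicted that $\Db(X)$ has a full exceptional collection exactly when the big quantum cohomology is generically semisimple. Kuznetsov and Smirnov used the small quantum cohomology to predict the shape of the collection.

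Let $m$ be the index of $X$ and write $\omega_X=\cO_X(-m)$. The quantum spectrum $\QS_X=\mathrm{Spec}\,QH^*(X)|_{q=1}$ carries an action of $\mu_m$ and the function $c_1(X)$. Let $\QS_X^\times$ be the open subscheme where $c_1(X)\neq0$, and let $\QS_X^\circ$ be the union of the other connected components.

\begin{conjecture}[Kuznetsov--Smirnov, \cite{KS}]\label{conj}
Assume that the big quantum cohomology of $X$ is generically semisimple. Then there is an $\mathrm{Aut}(X)$-invariant decomposition
$$\Db(X)=\langle\cR,\cA,\cA(1),\dots,\cA(m-1)\rangle$$
in which $\cA$ is generated by an invariant exceptional collection of length $\mathrm{length}(\QS_X^\times)/m$. The residual category is a completely orthogonal sum $\cR=\bigoplus_{\xi\in\QS_X^\circ}\cR_\xi$, where $\cR_\xi$ is generated by an exceptional collection whose length is that of $\QS_X$ at $\xi$. The induced polarization $\mathbb{L}_{\cA}(-\otimes\cO_X(1))$ of $\cR$ sends $\cR_\xi$ to $\cR_{g\xi}$, for a generator $g$ of $\mu_m$.
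\end{conjecture}

Meng \cite{Meng} verified both conjectures for the 6-fold $Y$ parametrizing stable representations of the 3-Kronecker quiver of dimension $(2,3)$, by computing its quantum ring and mutating the collection of \cite{MM}. Other Kronecker moduli spaces have nonreduced quantum spectrum \cite{BGL}, so the general picture is more complicated. We treat all acyclic quivers and dimension vectors giving a Fano quiver moduli space in the sense of Definition \ref{fano}.

\begin{thm}\label{main}
Let $X$ be a Fano quiver moduli space of index $m$. Then $\Db(X)$ has a semiorthogonal decomposition with components $\cA_\xi$, indexed by the closed points of $\QS_X$, with the following properties.
\begin{enumerate}
\item $\cA_\xi$ is generated by an exceptional collection whose length is that of $\QS_X$ at $\xi$.
\item If $c_1(X)$ takes the same value at $\xi\neq\xi'$, then $\cA_\xi$ and $\cA_{\xi'}$ are completely orthogonal.
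\item The decomposition refines $\langle\cR,\cA,\dots,\cA(m-1)\rangle$. Here $\cR=\bigoplus_{\xi\in\QS_X^\circ}\cA_\xi$, and $\cA(j)$ collects the points where $c_1(X)$ lies in the $j$-th of $m$ sectors of angle $2\pi/m$. The induced polarization of $\cR$ sends $\cA_\xi$ to $\cA_{g\xi}$.
\end{enumerate}
\end{thm}

\begin{Corollary}\label{cor}
Every Fano quiver moduli space satisfies Dubrovin's Conjecture, and satisfies Conjecture \ref{conj} with $\mathrm{Aut}(X)$ replaced by its identity component.
\end{Corollary}

We do not prove invariance under the other components of $\mathrm{Aut}(X)$, which was obtained for $Y$ in \cite{Meng}.

The proof follows an exceptional collection as the quantum parameters move. We ask that every loop of parameters act, through the braid traced by the eigenvalues, as the twist by a line bundle. We call this structure a Stokes system. It is a strong form of the canonical decompositions envisaged by Kontsevich, see \cite{SS,HL2}. Toric Fano varieties have Stokes systems by homological mirror symmetry.

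The main step is Theorem \ref{tower}, which passes from towers of projective bundles to towers of Grassmann bundles. It is a categorical version of the abelian/non-abelian correspondence of \cite{HV,BCK}. We deform the abelian side to a family of categories of twisted $D$-modules. The twisting parameters at which some loop acts wrongly form a proper Zariski closed set. This set is invariant under a lattice of translations, so it is empty.

In Proposition \ref{onX} we descend from a suitable tower to $X$ through flips and projective bundles. This uses the framed moduli spaces of \cite{ER} and Mochizuki's device \cite{Moc} of adding complete flags to make all walls simple. The last section proves the complete orthogonality.

\section{Quiver Moduli Spaces and Their Quantum Spectra}

Let $Q$ be an acyclic quiver and $d$ a dimension vector with positive entries. Let $\Lambda$ be the lattice of integral linear forms $\theta$ with $\theta(d)=0$. A representation is $\theta$-semistable if $\theta\geq0$ on all its subrepresentations, and $\theta$ defines the line bundle $\bigotimes\det(\mathcal{U}_i)^{\theta_i}$. We put
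$$\kappa_{i\to j}(e)=d_ie_j-d_je_i,\qquad\kappa=\sum_{i\to j}\kappa_{i\to j}.$$

\begin{definition}\label{fano}
Assume that $\kappa(e)\neq0$ for $0<e<d$ and that the $\kappa$-unstable locus has codimension at least two. The moduli space $X$ of $\kappa$-stable representations is called a \emph{Fano quiver moduli space}. It is a smooth Fano variety with $\Pic(X)=\Lambda$ and $-K_X=\kappa$ by \cite{FRS}.
\end{definition}

\begin{construction}[Abelianization]
Replace each vertex $i$ by $d_i$ vertices of dimension one, which we call \emph{nodes}, and each arrow $i\to j$ by $d_id_j$ arrows between nodes. The resulting moduli space $X^{ab}$ is a smooth toric Fano variety with an action of $W=\prod S_{d_i}$.

Give each node $p$ a coordinate $\sigma_p$, up to a common translation, and a parameter $x_p\in\C^*$, with $\prod x_p=1$. To an arrow $p\to p'$ attach $w=\sigma_{p'}-\sigma_p$. The critical points of the multivalued function
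$$\Phi_x(\sigma)=\sum_{\text{arrows}}w(1-\log w)+\sum_p\sigma_p\log x_p$$
are the solutions of
\begin{equation}\label{bethe}
\prod_{\text{into }S}w=\prod_{p\in S}x_p\prod_{\text{out of }S}w\qquad\text{for all sets of nodes }S.
\end{equation}
The critical value is $u=\sum w$. These are also the critical points and values of the mirror Laurent polynomial of $X^{ab}$, and the Jacobi ring $J_x$ is its small quantum cohomology ring. The $W$-invariant parameters form the torus $\cK=\Lambda\otimes\C^*$. A critical point is \emph{regular} if the nodes over each vertex have distinct coordinates.
\end{construction}

Let $\Delta$ be the product over all vertices of the Vandermonde determinants of their nodes. Define $x^*\in\cK$ by $x_i^*=(-1)^{d_i-1}$.

\begin{Proposition}\label{ring}
For $x=x^*q$ we have $QH^*(X)|_q\cong J_x^W/\mathrm{Ann}(\Delta)$, compatibly with the $\Z/m$-gradings. The class $c_1(X)$ corresponds to $u$, up to a constant which vanishes if $m\geq2$. In particular, the length of $\QS_X$ at a $W$-orbit $\xi$ is the multiplicity of the sign representation in the part of $J_{x^*}$ supported on $\xi$.
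\end{Proposition}
\begin{proof}
This is the abelianization of quasimap quantum cohomology, see \cite{ZZ}. We recall the argument. For a symmetric polynomial $f$, let $I_f$ be the quasimap $I$-function with insertion $f$. Localization on graph spaces \cite{CK} writes $I_f$ as an invertible operator applied to a class which is polynomial in the equivariant parameter $z$. Let $\hat f$ be the value of this class at $z=0$. Then $f\mapsto\hat f$ is a graded ring homomorphism onto quasimap quantum cohomology, deforming the Kirwan map. Since $X$ is Fano, the target is $QH^*(X)$ by \cite{YZhou}.

By \cite{Webb}, $\Delta I_f$ is the toric $I$-function with insertion $\Delta f$ at $x=x^*q$. If $\Delta f$ vanishes in the toric quantum ring, the hypergeometric recursion rewrites this function as $z$ times a toric $I$-function with another insertion, which we may antisymmetrize. Hence $\hat f=0$. So $QH^*(X)|_q$ is a quotient of $J_x^W/\mathrm{Ann}(\Delta)\cong J_x^{\mathrm{sgn}}$. The latter has dimension $\dim H^*(X^{ab})^{\mathrm{sgn}}$, which equals $\dim H^*(X)$ by \cite{ES}. The claim on $c_1(X)$ follows from the grading.
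\end{proof}

\begin{construction}[Removing a sink]\label{sink}
Let a node with parameter $x$ receive $n$ arrows and emit none. Let $\tau^n=x$, and assume that the other coordinates are much smaller than $|\tau|$. The equation of this node has one solution close to $\tau$. Substituting it into $\Phi$ gives
$$n\tau+\Phi'_{x'}+\sum_{l\geq2}\delta_l .$$
Here $\Phi'$ is the potential of the quiver without the node, $x'_p$ is $x_p$ multiplied by one factor $\tau$ for each arrow from $p$ to the node, and $\delta_l$ is $\tau^{1-l}$ times a form of degree $l$ in the other coordinates. By the implicit function theorem, this can be iterated when the successive scales $|\tau|$ decrease fast enough.
\end{construction}

\section{Stokes Systems}

All categories below are smooth and proper, and $\Hom$ denotes the total graded Hom. In $\langle\cA,\cA'\rangle$ we have $\Hom(\cA',\cA)=0$.

Let $\Sigma\subset\C$ be a finite set with distinct real parts. A \emph{$\Sigma$-decomposition} is a semiorthogonal decomposition indexed by $\Sigma$ in order of decreasing real part. We transport it when $\Sigma$ moves. If $u'$ overtakes $u$, the pair $(\cA,\cA')$ becomes the right mutation $(\cA',\mathbb{R}_{\cA'}\cA)$ when $\mathrm{Im}\,u'>\mathrm{Im}\,u$, and the left mutation $(\mathbb{L}_{\cA}\cA',\cA)$ otherwise. By the braid relations, transport depends only on the homotopy class of the motion.

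Transport to $e^{-i\varphi}\Sigma$ gives the decomposition \emph{in direction} $\varphi\in\mathbb{R}$, ordered by the \emph{height} $\mathrm{Re}(e^{-i\varphi}u)$. The initial segments in direction $\varphi+\pi$ are the left orthogonals of those in direction $\varphi$. A full positive turn of $\Sigma$ applies the Serre functor.

As in Picard--Lefschetz theory, disjoint discs covering $\Sigma$, with disjoint paths to $+\infty$, give a coarser decomposition. The component of a disc inherits a decomposition indexed by the points inside. Changing the paths changes it by a mutation equivalence.

\begin{Lemma}\label{gallery}
Suppose that a sequence of left and right mutations exchanges each pair of components exactly once, and ends at the decomposition whose initial segments are the left orthogonals of the original ones. Then every step coincides with the right mutation.
\end{Lemma}
\begin{proof}
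The last component $\mathcal{T}$ travels to the front. The subcategory generated by the components behind it only increases, and it ends as ${}^\perp\mathcal{T}$. So each component that it passes lands in ${}^\perp\mathcal{T}$. Inductively, these steps are right mutations and leave $\mathcal{T}$ unchanged. Now take the quotient by $\mathcal{T}$ and use induction on the number of components.
\end{proof}

\begin{definition}
Let $Y$ be smooth and projective. Let $U$ be a connected complex manifold with a homomorphism $\pi_1(U)\to\Pic(Y)$, $\gamma\mapsto L_\gamma$. Let $\Sigma(x)$ be the set of roots of a monic polynomial depending holomorphically on $x\in U$, with nonzero discriminant. A \emph{Stokes system} is a $\Sigma(x_0)$-decomposition of $\Db(Y)$ into exceptional objects such that each loop $\gamma$ avoiding the discriminant transports it to its twist by $L_\gamma^{-1}$.
\end{definition}

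\begin{Lemma}\label{cluster}
Suppose that over a connected open set $U'\subset U$ a part $\Sigma'$ of $\Sigma$ is cut out by a continuously varying disc. For a loop which is contractible in $U'$, the braid traced by $\Sigma'$ fixes the decomposition of the component of this disc.
\end{Lemma}
\begin{proof}
Transport in $U'$ changes this decomposition by the braid of $\Sigma'$ and by an equivalence. So it suffices to treat a small meridian of the discriminant. Along it, the disc and its path to infinity can be kept fixed, and $L_\gamma$ is trivial.
\end{proof}

We use toric homological mirror symmetry in the following form.

\begin{thm}\label{toric}
Let $P$ be a smooth toric Fano variety whose general mirror Laurent polynomial has nondegenerate critical points with distinct values. Then $P$ has a Stokes system over $\Pic(P)\otimes\C^*$, indexed by these values.
\end{thm}

Here is how this statement is read from the literature. All the mirror polynomials are nondegenerate at infinity, since the faces of their Newton polytope are unimodular simplices. Their Fukaya--Seidel categories therefore form a local system. Thimbles give full exceptional collections in it, and Hurwitz moves act by mutations \cite{Sei,GPS1}. The fibre is $\Db(P)$ by \cite{GPS2,Kuw,PZ2}, as assembled in \cite{FZ}.

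Turning one coefficient translates the skeleton \cite{PZ2} and moves the twisted polytope sheaves of \cite{PZ1} with it. Hence the monodromy twists every line bundle by the corresponding toric divisor, as in \cite{Han}. The sign is fixed by the loop $-K_P$, which gives the Serre functor. An autoequivalence fixing all line bundles is an automorphism acting trivially on $\Pic(P)$ by \cite{BO}. Such an automorphism lies in the identity component, so it fixes all exceptional objects.

\medskip
We now descend Stokes systems along contractions. A \emph{ring of size $l$} is a union of small discs centred at the $l$-th roots of a nonvanishing function $g(x)$. Let $\pi:Y\to\bar Y$ be a projective bundle, or the contraction of a standard flip $Y\dashrightarrow Y'$ given by a simple GIT wall-crossing. Its exceptional locus $i:P\hookrightarrow Y$ is a $\PP^{l+f-1}$-bundle $p:P\to S$ over a connected base, with normal bundle $\cO(-1)^f$ on the fibres. For a projective bundle $f=0$. We assume $l\geq2$.

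\begin{Lemma}\label{descent}
Suppose that $Y$ has a Stokes system and that, up to translation, $\Sigma(x)$ lies in a ring of size $l$, together with a small central disc if $f>0$. Assume that the ring contains points of $\Sigma$, and that the winding number of $g$ along $\gamma$ is the degree of $L_\gamma$ on a contracted line. Assume also that the $L_\gamma$ include a bundle $L$ of degree one and the pullback of an ample bundle on $\bar Y$.

Then, for radial paths, the components of the ring are $i_*p^*\Db(S)\otimes L^k$ for $l$ consecutive values of $k$. If $f>0$, the central disc gives a Stokes system for $Y'$. If $f=0$, each disc gives a Stokes system for $S$ over a level set of $g$.
\end{Lemma}
\begin{proof}
The loop of class $L$ turns the ring by one step, so its components have the form $\cA,\cA\otimes L,\dots,\cA\otimes L^{l-1}$. Loops of winding number zero fix each disc. Hence all components are stable under tensoring with $\pi^*\mathrm{Perf}(\bar Y)$. If $f>0$, only one component survives on $Y\setminus P$. Since $l\geq2$, the category $\cA$ is supported on $P$.

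Fix $o\in S$ and consider objects $E,E'\in\cA$ supported on $p^{-1}(o)$. By Luna's theorem we may view them on $\mathrm{Tot}(\cO(-1)^f)\times\mathbb{A}^{\dim S}$. They satisfy $\Hom(E(j),E')=0$ for $0<j<l$. In particular a fibre coordinate $y:E(1)\to E$ acts by zero. Let $\mathrm{pr}$ forget this coordinate. The object $E$ is the cone of $y-\mathrm{pr}^*\mathrm{pr}_*(y)$ from $\mathrm{pr}^*\mathrm{pr}_*E(1)$ to $\mathrm{pr}^*\mathrm{pr}_*E$. So it is the direct image of $F=\mathrm{pr}_*E$ from the divisor $y=0$. Moreover
$$\Hom(E(j),E')=\Hom(F(j),F')\oplus\Hom(F(j+1),F')[-1].$$
Thus $F,F'$ satisfy the same condition with $(f,l)$ replaced by $(f-1,l+1)$.

After $f$ steps, $E=i_*F$ and $\Hom(F(j),F')=0$ for $0<j<l+f$. By Beilinson's theorem, $F^\vee\otimes F'$ restricts on the fibre to a sum of shifts of $\cO$. By semicontinuity, the cohomology sheaves of the restriction of $F$ are locally free. On every line they are sums of one bundle $\cO(k)$, so they are sums of $\cO(k)$ on the whole fibre. Here $k=k(o)$ is the same for all $E$. Therefore $E$ lies in $\cA^k=i_*p^*\Db(S)\otimes L^k$.

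Tensoring a generator of $\cA$ with a perfect complex supported at $o$ shows that $\cA\subset\cA^{k(o)}$ over a neighbourhood of $o$. So $k(o)$ is locally constant on the support of $\cA$. A nonzero direct summand of $\cA$ is then an $S$-linear admissible subcategory of some $\cA^k\cong\Db(S)$. As $S$ is connected, $\cA=\cA^k$.

The remaining component is $\Db(Y')$, and twisting followed by mutation induces on it the twist by the same line bundle \cite{BFK,HL1}. The last two assertions follow.
\end{proof}

The first paragraph also shows that a ring of size $l\geq2$, turned by one step by some loop, is empty if some ample class has winding number zero.

\section{Towers of Grassmann Bundles}

In this section the quiver has vertices $0,1,\dots,N$, arrows increase the label, and $d_0=1$. For $v\geq1$ put $n_v=\sum_{i\to v}d_i$. We assume
\begin{equation}\label{hyp}
n_v>d_v,\qquad\kappa_v>0,\qquad n_v\text{ is prime or }d_v\in\{1,n_v-1\}.
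\end{equation}
The Fano quiver moduli space $Z$ is then a tower of Grassmann bundles of quotients \cite{Craw}.

Let $Z_v$ be the tower in which the vertices above $v$ are abelianized, and let $\cK_v=\Pic(Z_v)\otimes\C^*$. For general $x\in\cK_v$, let $\Sigma_v(x)$ be the set of values of the critical points which are regular at the vertices $1,\dots,v$.

For suitable parameters, iterating Construction \ref{sink} produces $\chi(Z_0)$ nondegenerate critical points, hence all of them. By \eqref{hyp}, distinct sets of $d_v$ roots of unity of order dividing $n_v$ have distinct sums. So for general $x\in\cK_v$ all critical points are nondegenerate and $\Sigma_v(x)$ has $\chi(Z_v)$ elements.

\begin{thm}\label{tower}
Each $Z_v$ has a Stokes system over $\cK_v$ indexed by $\Sigma_v$. In particular this holds for $Z=Z_N$.
\end{thm}

The case $v=0$ is Theorem \ref{toric}, and we pass from $v-1$ to $v$. Write $r=d_v$, $n=n_v$ and $U=\C^r$. Let $B$ be the tower on the vertices below $v$, and let $\cV$ be the rank $n$ bundle on $B$ of which the universal bundle at $v$ is a quotient.

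The nodes above $v$ form a $GL(U)$-equivariant tower of projective bundles over $B$. All constructions below are made with this tower included. It splits each category into line bundle twists of the category without it, compatibly with all our functors, so we omit it from the notation.

\subsection{A Family of Categories}

\begin{construction}
Consider triples consisting of a map $z:\cV\to U$, a complete flag $U=U^0\supset\dots\supset U^r=0$ and an endomorphism $T\in\mathfrak{sl}(U)$ preserving the flag. We require that the image of $z$ generate $U$ under $T$. The group $GL(U)$ acts freely on these triples.

The eigenvalues $t_i$ of $T$ on $L_i=U^{i-1}/U^i$ map the quotient to the Cartan subalgebra $\ft$. The fibre $Y_t$ parametrizes chains of elementary modifications of $\cV[T]$ at $t_1,\dots,t_r$. It is a tower of $r$ bundles with fibre $\PP^{n-1}$ over $B$, with tautological bundles $L_1,\dots,L_r$. For regular $t$ it is $Z_{v-1}$.

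Quantize the space of pairs (flag, $T$) by the Rees algebra $\mathcal{D}_\hbar$ of the universal sheaf of twisted differential operators on $\Fl(U)$, see \cite{BB}. Microlocalize it \cite{KaS}, restrict to our open set of triples, and consider $GL(U)$-equivariant perfect right modules. For $a\in\Z^r$ and $\rho=(r-1,\dots,0)$, put
$$P_a=L^{a-\rho}\otimes\mathcal{D}_\hbar,\qquad\cP_a=\Db(B)\otimes P_a .$$
We take the finite vectors for the action of $\C^*$ scaling $T$ and $\hbar$. The $\cP_a$ then generate a graded smooth and proper family of categories $\cC_{t,\hbar}$ over $\ft\times\mathbb{A}^1$, with $\cC_{t,0}=\Db(Y_t)$.

Tensoring by $L^\chi$ gives an equivalence from $\cC_{t,\hbar}$ to $\cC_{t+\hbar\bar\chi,\hbar}$, where $\bar\chi$ is the image of $\chi$ in $\ft\cong\C^r/\C$. It sends $P_a$ to $P_{a+\chi}$. In particular $\Pic(Z_v)$ acts on each fibre.
\end{construction}

The support of a graded Hom complex is a closed cone in $\ft\times\mathbb{A}^1$. So a vanishing at the origin holds everywhere. We write $\cC=\cC_{0,1}$, and $\Omega$ denotes any set of $n$ consecutive integers.

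\begin{Lemma}\label{facts}
The category $\cC$ has the following properties.
\begin{enumerate}
\item[(a)] The $\cP_a$ with $a\in\Omega^r$ form a semiorthogonal decomposition. For any $a$ and $p$, the category $\cP_a$ lies in the span of the $\cP_b$ with $b_i\in\Omega$ for $i\leq p$ and $b_i=a_i$ for $i>p$.
\item[(b)] Let $a,b\in\Omega^r$ with $\Hom(\cP_a,\cP_b)\neq0$. For each $k$, the last $k$ entries of $a$ can be matched with the last $k$ entries of $b$ so that $a_i\leq b_j$ for matched entries. The permutations of $a$ generate the tensor product of $\Db(B)$ with the derived category of a block of category $\cO$.
\item[(c)] There are exact endofunctors $\Theta_i$, linear over $B$, with the following effect. If $a_i=a_{i+1}$ then $\Theta_iP_a=0$. Otherwise $\Theta_iP_a$ is a shift of the cone of a map between $P_a$ and $P_{s_ia}$.
\item[(d)] There is a functor $\Gamma:\cC\to\Db(Z_v)$, linear over $B$ and commuting with $\Pic(Z_v)$, whose two adjoints agree up to shift. It kills $P_a$ if $a$ has a repeated entry. Otherwise $\Gamma P_a$ is a shift of the Schur functor $S^\lambda U$, where $\lambda+\rho$ is the decreasing rearrangement of $a$. If $\Gamma^!$ is the right adjoint, $\Gamma^!\Gamma P_a$ lies in the span of the $P_{wa}$, $w\in S_r$.
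\end{enumerate}
\end{Lemma}
\begin{proof}
Part (a) holds on $Y_0$ by the projective bundle formula, hence in the whole family.

For (b), we first check that the Hom complexes do not change if we drop the generation condition. It suffices to do so at $\hbar=0$. Stratify the removed locus by the dimension $k$ of the quotient $U''$ of $U$ by the $T$-span of the image of $z$, and by the relative position of the flag. The determinant of the normal bundle of a stratum has degree $nk$ in $U''$, because the contributions of $T^*\Fl(U)$ and $\mathfrak{gl}(U)$ cancel. The bundle $L^{b-a}$ has degree at least $-k(n-1)$. So the local cohomology has no invariants \cite{Tel,HL1}.

Weakly equivariant $D$-modules on $\Fl(U)$ give the integral category $\cO$, and $P_a$ corresponds to a Verma module $M_a$. The Hom complexes are thus computed from
$$\mathrm{Ext}^*_{\cO}\big(M_a,\ M_b\otimes\mathrm{Sym}(\cV\otimes U^*)\big).$$
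The second argument has a Verma filtration with factors $M_{b'}$, where $b'\leq b$ entrywise. If $\mathrm{Ext}^*(M_a,M_{b'})\neq0$, then $b'$ is obtained from $a$ by transpositions, each moving a larger entry to a later position \cite{Hum}. This gives the matching. If $b$ is a permutation of $a$, only $\mathrm{Sym}^0$ contributes.

For (c) and (d), use direct and inverse images of $D$-modules along the $\PP^1$-fibrations of $\Fl(U)$ and along $\Fl(U)\to\mathrm{pt}$. Modulo $\hbar$, their kernels lie over $\mathfrak{sl}(U)$. Our open set is defined by a condition on $(z,T)$ alone, which for $T=0$ says that $z$ is surjective. So these functors and their adjunctions restrict to it. The formulas are the Borel--Weil--Bott theorem and the BGG resolution.
\end{proof}

\subsection{A Vanishing Theorem}

\begin{Lemma}\label{match}
Let $a,b\in\Z^r$ with $\Hom(\cP_a,\cP_b)\neq0$. For each $k$, the last $k$ entries of $a$ and $b$ can be matched so that no matched pair has $0<a_i-b_j<n$.
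\end{Lemma}
\begin{proof}
For a multiset $\mu$ of size $k$, let $\mathcal{S}_\mu$ be the span of the $\cP_a$ whose last $k$ entries form $\mu$. It is stable under $\Theta_i$ for $i>r-k$. Choose an element of $\mu$, and let $\mathcal{S}'$ be the span of the $\mathcal{S}_{\mu'}$ obtained by replacing it with an element of $\Omega$. By Lemma \ref{facts}(a), $\mathcal{S}'$ contains those generators of $\mathcal{S}_\mu$ in which the chosen element has position $r-k+1$. Applying the $\Theta_i$ gives $\mathcal{S}_\mu\subset\mathcal{S}'$.

If there is no matching, Hall's theorem gives subsets $I,J$ of the last $k$ positions with $|I|+|J|>k$ and $0<a_i-b_j<n$ for all $i\in I$, $j\in J$. These entries lie in a common $\Omega$. Move the other entries among the last $k$ into $\Omega$ as above, and then the first $r-k$ entries by Lemma \ref{facts}(a). Any matching of the resulting vectors pairs one of the $a_i$, $i\in I$, with one of the $b_j$, $j\in J$. So all Homs vanish by Lemma \ref{facts}(b).
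\end{proof}

Let $\zeta=e^{2\pi i/n}$. Let $c=(c_1,\dots,c_r)$ be positive, and either strictly increasing or constant. Put $u_a=\sum c_i\zeta^{a_i}$. A \emph{packet} is a class of vectors $a$ modulo $n\Z^r$, taken also modulo permutations when $c$ is constant. Define
$$\mathrm{Box}(\varphi)=\{a\in\Z^r:\ |2\pi a_i/n-\varphi|\leq\pi\text{ for all }i\}.$$
Order the packets by nonincreasing height of $u_a$ in direction $\varphi$, breaking ties arbitrarily. For an initial segment $I$, let $\cA_I(\varphi)$ be the span of the $\cP_a$ with $a\in\mathrm{Box}(\varphi)$ belonging to a packet of $I$.

\begin{Lemma}\label{spans}
The flags $\cA_I(\varphi)$, for varying $\varphi$, come from one $\{u_a\}$-decomposition of $\cC$. Different packets with the same $u_a$ give completely orthogonal summands of its component. For strictly increasing $c$, these decompositions are transported into each other as $c$ varies.
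\end{Lemma}
\begin{proof}
Let $a\in\mathrm{Box}(\varphi+\pi)$ and $b\in\mathrm{Box}(\varphi)$. If $a_i-b_j\leq0$ or $a_i-b_j\geq n$, then
$$\cos(2\pi a_i/n-\varphi)\geq\cos(2\pi b_j/n-\varphi),$$
with equality only if $a_i\equiv b_j$ modulo $n$. By Lemma \ref{match} and Abel summation, $\Hom(\cP_a,\cP_b)\neq0$ implies that $u_a$ is strictly higher than $u_b$, or that $a$ and $b$ lie in the same packet.

Choose half-open boxes. The matrix of these Hom complexes, relative to $B$, is triangular. For constant $c$ we order the members of a packet using any strictly increasing $c$. Both families are bases of the Grothendieck group of a fibre of $Y_0\to B$, so the diagonal entries have rank $\pm1$. Tensoring with them therefore kills no nonzero object of $\Db(B)$. It follows that
$$\cC=\langle\cA_I(\varphi),\ \cA_{I^c}(\varphi+\pi)\rangle,$$
and that these spans do not depend on the choice of half-open boxes.

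Now increase $\varphi$ by $\pi$. Two packets with different $u_a$ change order once, and we exchange packets with equal $u_a$ once at the start. The packets of a half-open box form a semiorthogonal decomposition by Lemma \ref{facts}(a,b), so each exchange is a left or right mutation. By Lemma \ref{gallery} it is the right mutation. This proves the first claim.

For two packets with equal $u_a$ we may start from either order. Two right mutations then restore the pair, so it is completely orthogonal. Finally, for general fixed $\varphi$ the flags are locally constant in $c$, except for exchanges of packets whose $u_a$ collide. These packets are orthogonal, so any small detour around the collision has the same effect.
\end{proof}

\subsection{Proof of Theorem \ref{tower}}

\emph{Step 1: the starting collection.} Choose $x\in\cK_{v-1}$ as follows. The nodes above $v$ have very large and rapidly increasing scales. The nodes over $v$ have scales $Rc_i$, with $\prod c_i=1$, $c_1\ll\dots\ll c_r$ and $R\gg0$. The parameters left for $B$ by Construction \ref{sink} are fixed and general.

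Then $\Sigma_{v-1}(x)$ consists of nested rings, and Lemma \ref{descent} applies to the successive projective bundles. The discs given by the nodes above $v$ will not move in Steps 1 and 3, so we work inside one of them. Up to translation and rotation, its points are
\begin{equation}\label{points}
nR\,u_a+u'_j+o(1)\qquad(R\to\infty),
\end{equation}
where the $u'_j$ are critical values for $B$.

After twisting the Stokes system of $Z_{v-1}$ by a line bundle, radial paths of arguments $2\pi a_i/n$ give the objects $E_j\otimes L^{a-\rho}$, with $E_j\in\Db(B)$. The $u'_j$ and $E_j$ depend only on $\sum a_i$, because the loop of class $L_iL_k^{-1}$ shifts $a$ and keeps the parameters of $B$ fixed. The objects $E_j\otimes P_a$ extend this to a decomposition $\mathbf{E}_{t,\hbar}$ of every $\cC_{t,\hbar}$.

Let $\gamma_{ik}$ be the loop of class $(L_iL_k^{-1})^n$ which turns the $i$-th ring once and the $k$-th ring once backwards. Mutation across a projective bundle is the twist by its relative canonical bundle, up to shift. So on $Y_t$ this loop produces objects $E\otimes L^\chi$ with $E$ and $\chi$ independent of $t$. It acts as the twist by $L_{\gamma_{ik}}^{-1}$ for regular $t$, hence on $Y_0$, hence in the whole family. For $\hbar=1$, this twist relates two fibres whose parameters differ by $n$ times a root.

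\emph{Step 2: loops in the cosets of $\cK_v$.} Let $\Pi$ be the fundamental group of the complement of the discriminant in $\cK_{v-1}$. The projection of this complement to $\cK_{v-1}/\cK_v$ is a fibration over a Zariski open set. So the fundamental group of a general fibre has as image a finitely generated normal subgroup $\Pi_0\subset\Pi$. For $\gamma\in\Pi_0$ we have $L_\gamma\in\Pic(Z_v)$.

Let $\mathcal{B}\subset\ft\times\mathbb{A}^1$ be the set of points where some $\gamma\in\Pi_0$ fails to transport $\mathbf{E}_{t,\hbar}$ to $\mathbf{E}_{t,\hbar}\otimes L_\gamma^{-1}$. Two full exceptional collections $(E_i)$ and $(F_i)$ agree up to shifts exactly when $\Hom(E_i,F_j)=0$ for $i>j$. It suffices to test generators of $\Pi_0$, so $\mathcal{B}$ is a closed cone. By induction it misses the points $(t,0)$ with $t$ regular. Hence its slice $\mathcal{B}_1$ at $\hbar=1$ is a proper Zariski closed subset of $\ft$.

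Since $\Pi_0$ is normal, the condition defining $\mathcal{B}_1$ is unchanged if we first transport the collection along $\gamma_{ik}$. It is also unchanged by twisting. By Step 1, $\mathcal{B}_1$ is invariant under $n$ times the root lattice. This lattice is Zariski dense, so $\mathcal{B}_1$ is empty. Thus in $\cC$ every loop in a general coset of $\cK_v$ acts by the expected twist, whichever path we use to reach that coset.

\emph{Step 3: moving to $\cK_v$.} Call a subcategory of $\cC$ \emph{saturated} if it is stable under $\Gamma^!\Gamma$. Fix a general direction $\varphi$. A half-plane cuts an arc out of a ring, and the radial paths of this arc can be straightened inside the half-plane. So the flag of $\mathbf{E}_{0,1}$ in direction $\varphi$ is that of Lemma \ref{spans}, refined by the $E_j$.

By that Lemma, this description persists when we move $c$ to $c_i=e^{\eta\epsilon_i}$. Here $\eta>0$ is small, and $(\epsilon_i)$ is general and increasing with sum zero. The points now form groups according to $\sum\zeta^{a_i}$. Each group is a completely orthogonal sum over the packets for constant $c$, so we may treat these packets separately.

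By Lemma \ref{facts}(b), the collection of one packet has the form $M'_a\boxtimes E_j$, where $a$ runs through the permutations of a vector. Homs between these objects can only increase both indices. Let $\eta$ decrease until $R\eta$ is a small constant. By \eqref{points}, the order of the heights remains a refinement of this product order. So only orthogonal pairs are exchanged.

At the end, the points with the same $j$ and permuted $a$ form a tiny cluster, which collapses when $\eta=0$. We have reached a general point of $\cK_v$. The flag of the coarsened decomposition there is generated by sets of objects $E_j\otimes P_a$ which are invariant under permutations of $a$. By Lemma \ref{facts}(d) it is saturated.

\emph{Step 4: applying $\Gamma$.} The functor $\Gamma^!\Gamma$ is self-adjoint up to shift, so orthogonals and mutations of saturated subcategories are saturated. By adjunction, $\Gamma$ sends saturated decompositions to decompositions of $\Db(Z_v)$, compatibly with mutations. The image of the flag in Step 3 is generated by subsets of Kapranov's collection $E_j\otimes S^\lambda U$. So each point of $\Sigma_v$ contributes one exceptional object, and the other points contribute zero.

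Take a general loop $\gamma$ in $\cK_v$ and push it into a nearby general coset. The new braid is a cable of the old one. By Step 2, $\gamma$ transports the coarsened decomposition to its twist by $L_\gamma^{-1}$. Applying $\Gamma$ gives a Stokes system for $Z_v$. \qed

\section{Legs, Framing and Flips}

We return to a Fano quiver moduli space $X$ for $(Q,d)$.

\begin{construction}\label{enlarge}
A \emph{leg} at a vertex $i$ with $d_i\geq2$ is a chain of arrows from $i$ through new vertices of dimensions $d_i-1,\dots,1$. A \emph{tail} is a new vertex of dimension one receiving $\nu_i$ arrows from each $i$, where $\sum\nu_id_i\geq2$. Legs and tails are called \emph{appendages}.

Attach to $Q$ one \emph{outer} leg at each vertex with $d_i\geq2$. Attach also a finite list of \emph{inner} appendages, which depends only on $(Q,d)$ and is specified in Lemma \ref{cancel}. Finally, add a \emph{framing} vertex $0$ of dimension one with $\nu^0_i$ arrows to each vertex $i$ of $Q$. We take the $\nu_i^0$ large and general, subject to the numbers $n_i$ being prime.

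The new quiver $\tilde Q$ satisfies \eqref{hyp}. Let $\tilde\kappa$ be its anticanonical character. By Theorem \ref{tower}, its tower $Z$ has a Stokes system indexed by the set $\Sigma(x)$ of regular critical values.

Put $\alpha_0=0$, and $\alpha_i=1$ on $Q$. On the appendages choose small positive numbers $\alpha_v$, nonincreasing along each leg. Define
$$\theta=\sum_{i\to j\text{ in }\tilde Q}\min(\alpha_i,\alpha_j)\,\kappa_{i\to j}.$$
It is close to the character $\kappa$ of $Q$, positive on the appendages and zero on the framing vertex. We fix a point $\alpha^*$ at which all inner $\alpha_v$ are equal and exceed the outer ones, and which is otherwise general. We keep $\alpha$ in a small neighbourhood of $\alpha^*$.
\end{construction}

A nonzero dimension vector $e$ supported away from $0$ is \emph{admissible} if it satisfies two conditions. Along each leg, continued by a final $0$, its consecutive differences are $0$ or $1$. Each tail shares its side of the partition into $e$ and its complement with part of a neighbouring vertex.

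Such an $e$ is primitive, already on $Q$ and the outer legs, and $\tilde\kappa(e)\geq2$. Put $\beta(e)=\theta(e)/\tilde\kappa(e)$. It vanishes only when $e$ contains everything except the framing vertex. Let $X_\beta$ be the moduli space of $\tilde Q$ for the stability $\theta-\beta\tilde\kappa$.

\begin{Lemma}\label{walls}
If $\beta(e)=\beta(e')$, then $e$ and $e'$ agree on $Q$ and the outer legs. For general $\alpha$ we have $e=e'$.

For general $\alpha$, the space $X_\beta$ is $Z$ for $\beta\ll0$. While $\beta<0$ increases, it changes only at some of the $\beta(e)$, by a flip as in Lemma \ref{descent} with $l=\tilde\kappa(e)$. For $\beta$ just below $0$, it is the fibre product over $X$ of the flag bundles and projective bundles given by the appendages and the framing.
\end{Lemma}
\begin{proof}
Suppose that $e|_Q$ and $e'|_Q$ are not proportional. Then $\kappa(e)\tilde\kappa(e')-\kappa(e')\tilde\kappa(e)$ is a nonconstant affine function of $\nu^0$, so $\beta(e)\neq\beta(e')$. If they are proportional, compare the constant terms and then the coefficients of the general $\alpha_v$, moving away from $Q$. This shows that $e$ and $e'$ are proportional on the corresponding vertices, hence equal there by primitivity.

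For $\beta\leq0$ the stability is positive on the appendages. In each stable factor of a semistable representation, the maps into these vertices are therefore surjective. Along a leg, the differences for the various factors are nonnegative and add up to $1$. So the factors not containing $0$ are admissible, and no two of them can agree on $Q$ and the outer legs.

A strictly semistable representation thus has exactly two stable factors: $E$ of dimension $e$, and $F$. The wall-crossing replaces $\PP\mathrm{Ext}^1(F,E)$ by $\PP\mathrm{Ext}^1(E,F)$ over the product of their moduli spaces. The two ranks differ by $\tilde\kappa(e)$. A character $L$ has degree $L(e)$ on the contracted lines. The last statement holds because $\theta$ is close to $\kappa$, as in \cite{ER}.
\end{proof}

Fix a large constant $C$. For small $s>0$, let $U_s(\alpha)$ be the set of parameters with $C^{-1}<|x_v|s^{-\theta_v}<C$ for all $v$. Write $x^e=\prod x_v^{e_v}$.

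\begin{Lemma}\label{rings}
As $s\to0$, uniformly in $\alpha$ and $x\in U_s(\alpha)$, every $u\in\Sigma(x)$ satisfies
$$(u/l)^l=\pm x^e(1+o(1)),\qquad l=\tilde\kappa(e),$$
for an admissible $e$ with $\beta(e)\leq0$. For general $\alpha$ and $\beta<0$, at most $\chi(X_\beta)$ of these values have $\beta(e)>\beta$.
\end{Lemma}
\begin{proof}
Take a sequence of regular critical points with $s\to0$, and let $D$ be the diameter of the set of coordinates. The equation \eqref{bethe} of the framing vertex bounds $D$ from below. Divide the coordinates by $D$ and the parameters by $D^{\tilde\kappa}$, and pass to a convergent subsequence. Group the nodes according to their limits.

The rescaled parameters of the appendages tend to $0$. The nodes over a leg vertex are distinct roots of one monic polynomial, which therefore tends to the polynomial whose roots are the nodes over the preceding vertex. So in each group the number of nodes is nonincreasing along each leg. Likewise, a tail lies in the group of one of its neighbours. Hence each group not containing $0$ has an admissible dimension vector $e$.

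Equation \eqref{bethe} for such a group shows that $x^eD^{-\tilde\kappa(e)}$ has a finite nonzero limit. All these groups then have the same $\beta(e)$, and by Lemma \ref{walls} there is only one. If $\tau$ is its position relative to the framing node, we get $\tau^l\sim\pm x^e$ and $u\sim l\tau$.

For the bound, divide the coordinates by $s^\beta$ instead. The critical points with $\beta(e)>\beta$ tend to $0$. The equations \eqref{bethe} tend to the Stanley--Reisner relations of $X_\beta^{ab}$. Each regular orbit contributes one sign representation. By semicontinuity there are at most $\dim H^*(X_\beta^{ab})^{\mathrm{sgn}}$ such orbits, and this number is $\chi(X_\beta)$ by \cite{ES}.
\end{proof}

\begin{construction}\label{effective}
We describe the critical points with $\beta(e)=0$. Divide all coordinates by $s$, and put the origin at the barycentre of the nodes of $Q$. The coordinates of these nodes are denoted by $\sigma$. The scale of an added vertex $v$ is now $s^{\alpha_v-1}$, which tends to infinity.

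For each appendage $A$, and for the framing, choose a regular nondegenerate solution $\tau_A$ of its own equations at $\sigma=0$. For general $\alpha$, Construction \ref{sink} supplies as many choices as the Euler characteristic of the fibre in Lemma \ref{walls}. Distinct appendages interact only through $\sigma$. Eliminating their nodes turns the potential into
\begin{equation}\label{eff}
\sum_Au_A+\Phi_{x'}(\sigma)+\sum_A\sum_{l\geq2}\delta_{A,l}(\sigma).
\end{equation}
Here $\Phi$ is the potential of $Q$, $x'\in\cK$, and $u_A$ is the critical value of $A$ at $\sigma=0$.

The term $\delta_{A,l}$ is a $W$-invariant form of degree $l$, and it is homogeneous of degree $1-l$ in $\tau_A$. It is $O(R_A^{1-l})$, where $R_A$ is the smallest scale in $A$. For the framing it is the negative of the corresponding form for a tail of type $\nu^0$.

The last sum in \eqref{eff} tends to $0$ for bounded $\sigma$, so the Jacobi ring of \eqref{eff} is a small $W$-equivariant deformation of $J_{x'}$. For general $x$ it is reduced, and only regular orbits contribute to its sign part. We obtain $\chi(X)$ regular orbits for each choice of the $\tau_A$. If $x'$ is close to $x^*$, the number of them near $\xi\in\QS_X$ is the length at $\xi$, by Proposition \ref{ring}.
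\end{construction}

\begin{Proposition}\label{onX}
Let $\alpha$ be general and $s$ small, and fix the $\tau_A$. Then $X$ has a Stokes system over a neighbourhood of the compact torus in $\cK$, indexed by these $\chi(X)$ critical values of \eqref{eff}. It is the decomposition of the component of a disc in the Stokes system of $Z$.
\end{Proposition}
\begin{proof}
By Lemma \ref{rings}, $\Sigma(x)$ lies in concentric rings of radii about $s^{\beta(e)}$. We remove them from the outside, and claim that the points with $\beta(e)>\beta$ index a Stokes system for $X_\beta$ over $U_s(\alpha)$.

If $\beta(e)$ is not a wall, an ample class vanishes on $e$, and the ring is empty by the remark after Lemma \ref{descent}. If it is a wall, the Euler characteristic drops there, so the ring is nonempty by the bound in Lemma \ref{rings}. Lemma \ref{descent} then proves the claim in the next chamber.

Just below $\beta=0$, the number of remaining points equals the number found in Construction \ref{effective}, so these are all of them. They form nested rings, one for each added vertex, in order of increasing $\alpha_v$. For a leg vertex of dimension $k$, a regular solution uses $k$ of the $(k+1)$-th roots of a number, and their sum is minus the omitted root. Applying Lemma \ref{descent} to the corresponding projective bundles leads to $X$.
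\end{proof}

\section{Derived Category and Quantum Cohomology}

To prove orthogonality, we need to pull apart points of $\QS_X$ with the same eigenvalue. The inner appendages serve this purpose.

Let $k=\max(2,\max_id_i)$. For $2\leq l\leq k$, let $V_l$ be the span of the forms $\delta_{A,l}$ over all possible legs and tails $A$ and all regular nondegenerate $\tau_A$. Let $V_1$ be the space of $W$-invariant linear forms.

Consider a tail with a single arrow, from a vertex $i$ with $d_i\geq2$. Its form $\delta_{A,l}$ is a nonzero multiple of the $l$-th power sum of the nodes over $i$, plus products of lower power sums. So $V_1,\dots,V_k$ generate the ring of $W$-invariants. We may therefore fix $f=f_1+\dots+f_k$, with $f_l\in V_l$, taking distinct values at the points of $\QS_X$.

\begin{Lemma}\label{cancel}
There is a finite list of appendages, with parameters and solutions $\tau_A$, such that the following hold.
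\begin{enumerate}
\item The map $\psi=\sum_A(\delta_{A,2},\dots,\delta_{A,k})$ from the parameters to $V_2\oplus\dots\oplus V_k$ vanishes and is a submersion at this point.
\item All regular solutions of these appendages are nondegenerate, and any other choice of them changes $\sum u_A$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Choose finitely many general pairs $(A,\tau_A)$ whose forms span each $V_l$. Replace each by $k$ copies, with $\tau_A$ multiplied by the $k$-th roots of unity. By homogeneity $\psi=0$. Rescaling the copies separately shows, by a Vandermonde determinant, that $\psi$ is a submersion.

Now take two copies of this list, and multiply the solutions in the second by a small number $\epsilon$. The manifold $\psi^{-1}(0)$ projects submersively to the parameters of either list. Another choice of solutions changes $\sum u_A$ by $h_1+h_2$, where $h_j$ belongs to the $j$-th list. By homogeneity, $dh_j\neq0$ if the choice differs in that list.

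If it differs only in the second list, $h_1+h_2$ is nonconstant on $\psi^{-1}(0)$. If it differs in the first, move the first list so as to change $h_1$. The compensating change of $h_2$ tends to $0$ with $\epsilon$, so $h_1+h_2$ is again nonconstant. A general nearby point of $\psi^{-1}(0)$ satisfies (2).
\end{proof}

We use this list as the inner appendages in Construction \ref{enlarge}.

\begin{proof}[Proof of Theorem \ref{main}]
We begin at $\alpha=\alpha^*$. Place the inner appendages at the point of Lemma \ref{cancel}, with their solutions multiplied by their common scale $R\to\infty$. The outer legs and the framing have much larger scales. Their forms $\delta_{A,l}$ lie in $V_l$ and are $o(R^{1-l})$.

By the submersion property, we can choose the parameters holomorphically in a variable $\eta$, ranging over a small fixed disc, so that
$$\sum_A\delta_{A,l}=\eta R^{1-k}f_l\quad(2\leq l\leq k),\qquad\Phi_{x'}=\Phi_{x^*}+\eta R^{1-k}f_1 .$$
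The terms of higher degree are $O(R^{-k})$. Up to a constant, \eqref{eff} becomes
\begin{equation}\label{pert}
\Phi_{x^*}+R^{1-k}\big(\eta f+o(1)\big).
\end{equation}

Next we join these parameters to $U_s(\alpha)$, for a general $\alpha$ near $\alpha^*$, keeping $x'$ close to $x^*$. First move the inner parameters, at scale $R$, until the ratios of their successive scales are large constants. We do this along a path on which their solutions stay nondegenerate and our sum $\sum u_A$ stays different from the others. Then increase these ratios to the powers of $s$ prescribed by $\alpha$.

By Lemma \ref{rings}, the values with $\beta(e)<0$ stay far away throughout. The remaining values are those of Construction \ref{effective}, since their number is constant. So our $\chi(X)$ critical values stay in a disc containing no other point of $\Sigma$. By Proposition \ref{onX}, the component of this disc is equivalent to $\Db(X)$ all along the path.

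Up to translation, the values in it stay close to the eigenvalues of $c_1(X)$. Thus each eigenvalue $\lambda$ has its own disc, whose component $\cA_\lambda$ is constant up to equivalence.

Return to \eqref{pert}, with $\eta$ on a circle about $0$. A critical point near a point $\xi$ with eigenvalue $\lambda$ has value
$$\lambda+R^{1-k}\big(\eta f(\xi)+o(1)\big).$$
Indeed, near a critical point a holomorphic function differs from its critical value by $o(|\text{gradient}|)$. So the points in the disc of $\lambda$ separate into smaller discs indexed by the $\xi$. These give a semiorthogonal decomposition of $\cA_\lambda$ into categories $\cA_\xi$.

As $\eta$ runs through the circle, the smaller discs make one full turn. The loop is contractible, so by Lemma \ref{cluster} this turn fixes the decomposition. Hence the Serre functor of $\cA_\lambda$ preserves each $\cA_\xi$, and the $\cA_\xi$ are completely orthogonal. By Construction \ref{effective}, each is generated by an exceptional collection of the required length.

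Mutations inside $\cA_\lambda$ respect this direct sum. So after transport to $U_s(\alpha)$, the exceptional object attached to a critical point near $\xi$ still lies in $\cA_\xi$, for any choice of paths inside the disc. This proves (1) and (2).

For (3), use the Stokes system of Proposition \ref{onX}. If $m=1$, order the components with $\cR$ first. The induced polarization is then a shift of the inverse Serre functor of $\cR$, and we are done.

Let $m\geq2$. By homogeneity, the circle through $x^*$ of class $\cO_X(1)$ rotates the coordinates, and hence the eigenvalues, by $2\pi/m$. Divide the plane into $m$ equal sectors whose boundary rays contain no nonzero eigenvalue. Choose paths to infinity for the discs in the first sector, and use their rotations in the other sectors. Join the disc at $0$ to infinity along the first boundary ray.

The defining property of a Stokes system shows that successive sectors give $\cA,\cA(1),\dots,\cA(m-1)$. The same loop moves the path of the central disc across one sector, which is the mutation through $\cA$. It also moves the critical points near $\xi$ to those near $g\xi$. Hence the induced polarization sends $\cA_\xi$ to $\cA_{g\xi}$.
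\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Exceptional objects are rigid, so they are invariant under the identity component of $\mathrm{Aut}(X)$. In view of Theorem \ref{main}, it remains to check generic semisimplicity.

The ring $QH^*(Z)$ is generically semisimple by Proposition \ref{ring}, because the general potential of $\tilde Q$ has nondegenerate critical points. By Lemma \ref{walls}, $X$ is reached from $Z$ by simple wall-crossings with $l>0$, followed by contractions of projective bundles. At each step, the big quantum cohomology of the new variety is a direct factor of the previous one after a base change, by \cite{GYY} and \cite{IK}. So its discriminant is nonzero.
\end{proof}

\begin{remark}
For the 6-fold $Y$ of \cite{Meng}, the quantum spectrum consists of $13$ reduced points. The eigenvalue $0$ is simple, and each sector contains two simple eigenvalues and one double eigenvalue. Theorem \ref{main} gives a Lefschetz collection with blocks of sizes $(5,4,4)$, in which each block contains a completely orthogonal pair. This agrees with the collection of \cite{Meng}, where the two bundles exchanged by the outer involution form such a pair.
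\end{remark}

\end{document}
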